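\documentclass{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
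\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{RM-values of $p$-adic $\Theta$-functions over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\textbf{Abstract}
\end{center}
\noindent
Let $k$ be any totally real field. To two totally real quadratic extensions of $k$ we attach $p$-adic infinite products of cross-ratios, weighted by intersection numbers of geodesic tori. They are analogues of the CM-values of $p$-adic $\Theta$-functions studied by Giampietro, Darmon and Daas, and for $k=\Q$ they go back to Darmon and Vonk. We prove that every combination of these products that is orthogonal to the Hilbert cusp forms of weight two is algebraic. The resulting numbers satisfy a reciprocity law, factor in the style of Gross and Zagier, and generate class fields. For quadratic extensions of mixed signature, such as those considered by Guitart, Masdeu and Xarles, we prove algebraicity and factorisation for the twisted norms to CM genus fields. The proof deforms Hecke's theta series of weight one and does not assume Leopoldt's conjecture.

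\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Gross and Zagier \cite{GZ} found the prime factorisation of the norm of a difference of singular moduli. On a Shimura curve of genus zero the difference is replaced by a cross-ratio of four CM-points, which $p$-adic uniformisation expresses through the product
\[
\prod_{\gamma} [\tau_1,\tau_1',\gamma\tau_2,\gamma\tau_2'], \qquad [x,y,z,w]=\frac{(z-x)(w-y)}{(z-y)(w-x)}.
\]
Here $\gamma$ runs over a $p$-arithmetic group in a definite quaternion algebra. Giampietro and Darmon \cite{GD} conjectured the factorisation of its norm. Daas \cite{Daas} proved their conjecture once by CM-theory and once by deforming an Eisenstein series. The second method matters because similar products exist for points with real multiplication, where no abelian varieties are available to explain their algebraicity.

We prove such an algebraicity theorem over an arbitrary totally real base field. For example, let $k=\Q(\sqrt5)$, and let $\tau_1,\tau_2$ generate two distinct totally real quadratic extensions of $k$ in which $3$ is inert. Joining $\tau_i$ to its conjugate at both real places of $k$ gives a surface $C_i$ in the product of two upper half planes. If $\Gamma_i$ is the stabiliser of $\tau_i$ in $\SL_2(\cO_k[1/3])$, then the $3$-adic number
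\begin{equation}\label{example}
\prod_{\gamma\in\Gamma_1\backslash \SL_2(\cO_k[1/3])/\Gamma_2}[\tau_1,\tau_1',\gamma\tau_2,\gamma\tau_2']^{\,C_1\cdot\gamma C_2}
\end{equation}
is algebraic.

We fix the following data. Let $k$ be a totally real field, $B$ a quaternion algebra over $k$ (possibly the matrix algebra), and $K_1,K_2\subset B$ two non-isomorphic quadratic subfields. Let $p$ be an odd prime that is unramified in $k$. We assume:
\begin{itemize}
\item $B$ is split at $s\geq1$ real places, and these places split in both $K_1$ and $K_2$;
\item the primes of $k$ above $p$ are inert in both $K_1$ and $K_2$, and $B$ is split at exactly one of them, called $\fp$.
\end{itemize}
Such data exist for every $k$ and every such $p$. Put $L=K_1\otimes_kK_2$ and let $F$ be its third quadratic subfield over $k$. Then $F$ is totally real. Each prime of $k$ above $p$ splits in $F$ into two primes that are inert in $L$, and we write $\fp\cO_F=\fp_1\fp_2$. Let $R\subset B$ be an Eichler order of level prime to $p$, and let $\fn$ be $\fp$ times its reduced discriminant. We impose no condition on the orders $K_i\cap R$. Let $S$ be the set of primes of $k$ away from $p$ that ramify in both $K_i$ or divide the conductor of some $K_i\cap R$. A prime of $F$ is \emph{good} if it lies above neither $p$ nor $S$. A superscript $+$ denotes totally positive elements, $\fD$ denotes a different, and $\log$ is any branch of the $p$-adic logarithm.

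\subsection{The case of totally real extensions}

Let $\tau_i,\tau_i'$ be the fixed points of $K_i^\times$ on the $\fp$-adic upper half plane. Let $C_i\subset\mathcal H^s$ be the product of the geodesics preserved by $K_i^\times$, with a fixed orientation, and let $\Gamma_i$ be the group of elements of norm one in $K_i\cap R[1/p]$. For $m\in\cO_k^+$ write $R[1/p]_m$ for the set of elements of reduced norm $m$, and define
\[
\Theta_m=\prod_{b\in\Gamma_1\backslash R[1/p]_m/\Gamma_2}[\tau_1,\tau_1',b\tau_2,b\tau_2']^{\,C_1\cdot bC_2}\in k_\fp^\times .
\]
The exponent is the topological intersection number, which lies in $\{0,\pm1\}$.

Let $\Gamma_0(\fn)\subset\SL_2(k)$ consist of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $a,d\in\cO_k$, $b\in\fD_k^{-1}$ and $c\in\fn\fD_k$. Its cusp forms of parallel weight two have expansions $\sum_{m\in\cO_k^+}a_mq^m$ and admit a basis with rational coefficients \cite{Shi}. We write $S_2(\fn)$ for the $\Qpb$-span of such a basis. A \emph{relation} is a finitely supported family of integers $c=(c_m)$ such that $\sum c_ma_m=0$ on $S_2(\fn)$. Any $1+\dim S_2(\fn)$ indices support a non-zero relation. We put $\Theta_c=\prod_m\Theta_m^{c_m}$.

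\begin{theorem}\label{algebraic}
Suppose that $K_1$ and $K_2$ are totally real. Then $\Theta_c$ is algebraic for every relation $c$. A power of it lies in an abelian extension of $L$, and all its complex conjugates have absolute value one.
\end{theorem}

This applies to Equation \ref{example}, because $S_2(\fn)=0$ over $\Q(\sqrt5)$ when $\fn$ has norm less than $31$ \cite{Dem}.

The precise form of the theorem uses some notions from Section \ref{geodesics}. There we regard $R[1/p]$ as an oriented lattice $\Lambda$. A finite class group $\cC$ moves this lattice, which gives numbers $\Theta_m(t\Lambda)$ for $t\in\cC$. Class field theory identifies $\cC$ with $\Gal(H/L)$ for an extension $H$ that is dihedral over $F$. For each good prime $\fl$ that is inert in $L$, the lattice $\Lambda$ has \emph{$(i,\fl)$-neighbours} $\Lambda^\sharp$. They live in the quaternion algebra obtained from $B$ by switching the invariants at $\fp$ and at the prime below $\fl$. The integer $I_m(\Lambda^\sharp)$ is a finite weighted count of intersections of geodesic tori for that algebra. Finally, let $j_i\colon H\to\Qpb$ extend the embedding $F\to F_{\fp_i}=k_\fp\subset\Qpb$, let $w_i$ be the corresponding Frobenius element over $F$, and put $N_i(x)=j_i(x\cdot w_ix)$.

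\begin{theorem}\label{main}
Suppose that $K_1$ and $K_2$ are totally real. There are elements $x_{1,m},x_{2,m}\in H^\times\otimes\Q$, inverted by complex conjugation, with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For every $t\in\cC$ and every branch of the logarithm,
\[
\sum_{m\in\cO_k^+}\log\left(\Theta_m(t\Lambda)\,\frac{N_2(tx_{2,m})}{N_1(tx_{1,m})}\right)q^m\in S_2(\fn).
\]
\item Let $\fL$ be a prime of $H$ above a good prime $\fl$. If $\fl$ splits in $L$, then $\ord_\fL(x_{i,m})=0$. If $\fl$ is inert in $L$, there is an $(i,\fl)$-neighbour $\Lambda^\sharp$ such that
\[
\ord_\fL(tx_{i,m})=I_m(t\Lambda^\sharp)\quad\text{for all }m\text{ and all }t\in\cC.
\]
\end{enumerate}
\end{theorem}

For a relation $c$ put $x_{i,c}=\prod_m x_{i,m}^{c_m}$. A number killed by every branch of the logarithm is a root of unity. Part (a) therefore gives the reciprocity law
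\begin{equation}\label{reciprocity}
\Theta_c(t\Lambda)=\frac{N_1(tx_{1,c})}{N_2(tx_{2,c})}\quad\text{in }\Qpb^\times\otimes\Q,
\end{equation}
and Theorem \ref{algebraic} follows. Symmetries can force $\Theta_c$ to be a root of unity, but in general these numbers generate class fields. We call a character of $\cC$ \emph{odd} if it is non-trivial on complex conjugation.

\begin{corollary}\label{generate}
Suppose that $K_1$ and $K_2$ are totally real, and let $\psi$ be an odd character of $\cC$ whose four conjugates under $\Gal(L/k)$ are distinct. Assume that $S$ is empty, or that the function $a_\psi(\,\cdot\,,\Lambda)$ of Proposition \ref{unfold} is non-zero. Then there is a relation $c$ such that, for every $n\geq1$, the field $L(\Theta_c(t\Lambda)^n:t\in\cC)$ contains the extension of $L$ cut out by $\psi$.
\end{corollary}

\subsection{The case of mixed signature}

When $s<[k:\Q]$, the fields $K_i$ have complex places. For $s=1$ they are the almost totally complex fields for which Guitart, Masdeu and Xarles \cite{GMX} computed $p$-adic singular moduli. The formulas in \cite{GZ} and \cite{Daas} concern norms, and we obtain a formula of that kind in every signature.

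\begin{theorem}\label{mixed}
Let $M\subset H$ be a totally imaginary quadratic extension of $F$ in which $\fp_1$ and $\fp_2$ split, and let $\psi\colon\cC\to\{\pm1\}$ be the character of $LM/L$. For every relation $c$ there are $y_1,y_2\in M^\times\otimes\Q$ such that
\[
\prod_{t\in\cC}\Theta_c(t\Lambda)^{\psi(t)}=\frac{j_1(y_1)}{j_2(y_2)}\quad\text{in }\Qpb^\times\otimes\Q.
\]
A prime of $M$ above a good prime $\fl$ can occur in $y_i$ only if $\fl$ is inert in $L$ and split in $M$. In that case its exponent is $2\sum_{m,t}c_m\psi(t)I_m(t\Lambda^\sharp)$, for an $(i,\fl)$-neighbour $\Lambda^\sharp$ that does not depend on $c$.
\end{theorem}

\subsection{Parallels with earlier work}

Darmon and Vonk \cite{DV1} conjectured that the RM-values of rigid meromorphic cocycles are algebraic. For $k=\Q$, products of cross-ratios weighted by intersection numbers are studied in \cite{DV2}, together with their expected factorisation; see also \cite{DV3}. The shape of Theorem \ref{main}(b) is modelled on these conjectures. Darmon and Vonk have announced proofs of certain cases over $\Q$, as reported in \cite{Daas}, and Sprehe \cite{Spr} has established the predicted antisymmetry. The cocycles were extended to other base fields in \cite{GMX,Geh}. We know of no earlier algebraicity theorem for these invariants when $k\neq\Q$.

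The plan of differentiating a $p$-adic family of weight one, restricting it to the diagonal and projecting it to the ordinary part comes from Darmon, Pozzi and Vonk \cite{DPV} and from Daas \cite{Daas}. From \cite{Daas} we also take the observation that a parity condition at $p$ makes the algebraic part a finite sum. Those papers deform Eisenstein series, whereas we deform the cusp forms induced from $L$. Darmon, Lauder and Rotger \cite{DLR} discovered that deformations of such forms have logarithms of algebraic numbers as their coefficients.

Three further difficulties arise here. First, the $R=T$ theorem in \cite{Daas} is proved by bounding a tangent space. That bound uses Leopoldt's conjecture for $L$, which is known when $k=\Q$ and open in general. We show instead that classical points are dense in the deformation ring, by the method of B\"ockle \cite{Bo1} and Allen \cite{All}. Secondly, the theta series can be arbitrarily ramified at $S$, yet its diagonal restriction must keep level $\fn$ as it deforms. We arrange this by writing its local Kirillov functions in terms of traces. Thirdly, the derivatives of the Frobenius eigenvalues at $p$ contribute additional infinite sums, and we show that these are modular.

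\subsection{Outline of the paper}

Section \ref{geodesics} expresses the exponents in $\Theta_m$ through the Fourier coefficients of theta series of weight one over $F$. Section \ref{modularity} constructs explicit first order deformations of their Galois representations and proves that these are modular. Section \ref{analytic} computes the ordinary projection of the diagonal restriction of the derivative and deduces the results above.

\begin{remark}
Like those of \cite{GD,Daas}, our results concern cross-ratios. Formally, $\Theta_c$ is an alternating product of four values of rigid meromorphic cocycles, and we do not prove that the four values are separately algebraic. In mixed signature we treat only the characters in Theorem \ref{mixed}, since global units obstruct the construction of Section \ref{cocycles} for general characters.
\end{remark}

\section{Geodesics and theta series}\label{geodesics}

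We write $x\mapsto\bar x$ and $N$ for the conjugation and the norm of $L/F$, and $\nu\mapsto\nu'$ and $\Tr$ for the conjugation and the trace of $F/k$. A prime $v$ of $F$ is identified with its valuation, and $\varpi_v$ is a fixed uniformiser, also viewed as an id\`ele. Uniformisers correspond to arithmetic Frobenius elements.

\subsection{From quaternions to quadratic forms}

The rule $(x_1\otimes x_2)*b=x_1bx_2$ makes $B$ a line over $L$, and the adjoint of $x\in L$ for the reduced norm form is $\bar x$. As in \cite{HY,Daas}, there is therefore a unique map $Q\colon B\to F$ with $\Tr Q(b)=\Nm(b)$ and $Q(x*b)=N(x)Q(b)$.

Over a field containing $K_1$ and $K_2$, write $b=g_1(a_{uv})g_2^{-1}$, where $g_i\in\SL_2$ sends $(\infty,0)$ to the fixed points of $K_i^\times$. The field $L$ scales the four entries through its four $k$-embeddings, and the conjugates of $Q(b)$ are $a_{11}a_{22}$ and $-a_{12}a_{21}$. At $\fp$, the cross-ratio is $[\infty,0,a_{11}/a_{21},a_{12}/a_{22}]=a_{12}a_{21}/a_{11}a_{22}$. We may thus label $\fp_1$ and $\fp_2$ so that
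\[
[\tau_1,\tau_1',b\tau_2,b\tau_2']=-j_1(Q(b))/j_2(Q(b)).
\]
At a split real place, suppose that $\Nm(b)>0$. The geodesics $(0,\infty)$ and $(a_{12}/a_{22},a_{11}/a_{21})$ meet exactly when both conjugates of $Q(b)$ are positive. Their intersection number is then the sign of $a_{11}a_{21}$, up to a sign independent of $b$. At the other real places $Q$ is positive definite.

For $x\in L^\times$ with $N(x)\in F^+$, let $\sgn(x)$ be the product, over the $2s$ real places of $F$ that split in $L$, of the common sign of $x$ at the two places above. Choose $b_0\in B$ with $\beta=Q(b_0)\in F^+$ and $C_1\cdot b_0C_2=1$, and identify $L$ with $B$ by $x\mapsto x*b_0$. Then $Q=\beta N$. The intersection number attached to $x$ is $\sgn(x)$ if $Q(x)\in F^+$, and zero otherwise.

Let $U\subset L^\times$ be the image of $\Gamma_1\times\Gamma_2$. It has rank $2s$, hence finite index in the group of units of $\cO_L$ of norm one, and $\sgn$ is trivial on it.

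\begin{definition}
An \emph{oriented lattice} is a triple $(\Lambda,\beta,e)$, abbreviated to $\Lambda$, consisting of a $U$-stable $\cO_k[1/p]$-lattice in $L$, an element $\beta\in F^+$ and a sign $e$. For $\nu\in F^+$ we define the finite sum
\[
a(\nu,\Lambda)=e\sum_{x\in U\backslash\Lambda,\ \beta N(x)=\nu}\sgn(x).
\]
\end{definition}

From now on $\Lambda$ denotes $(R[1/p],\beta,1)$. We have shown that
\begin{equation}\label{thetanu}
\Theta_m=\Theta_m(\Lambda):=\prod_{\nu\in F^+,\ \Tr\nu=m}\left(-\frac{j_1(\nu)}{j_2(\nu)}\right)^{a(\nu,\Lambda)}.
\end{equation}

Let $\fq\mid p$ be a prime of $k$, with primes $v,v'$ of $F$ above it. We call $\nu\in F^\times$ \emph{even at $\fq$} if $v(\nu)\equiv v'(\nu)\bmod2$, and \emph{odd at $\fq$} otherwise. Since $v$ and $v'$ are inert in $L$, the form $\Tr(\beta N)$ is isotropic at $\fq$ exactly when $\beta$ is even at $\fq$. So $\beta$ is even at $\fp$ and odd at every other $\fq\mid p$. We will repeatedly use the following consequence of the ultrametric inequality:
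\begin{equation}\label{ultra}
\text{if }\Tr\nu\in\cO_k\text{ and }\nu\text{ is not integral at }\fq,\text{ then }v(\nu)=v'(\nu)<0.
\end{equation}
In particular, the $\nu$ that occur in Equation \ref{thetanu} have bounded denominators away from $\fp$. Only finitely many of them have a given denominator at $\fp$, and $-j_1(\nu)/j_2(\nu)=1-m/j_2(\nu)$. Hence the product converges.

\subsection{Class fields and neighbours}

Let $T$ be the kernel of $N$, viewed as a torus over $F$. An element $t=(t_f,t_\infty)\in T(\A_F)$ sends $(\Lambda,\beta,e)$ to $(t_f\Lambda,\beta,e\sgn t_\infty)$. Let $\mathcal K\subset T(\A_{F,f})$ be the stabiliser of $\Lambda$, and put
\[
\cC=T(F)\backslash T(\A_F)/\mathcal K\cdot\ker(\sgn).
\]
The numbers $a(\nu,t\Lambda)$ depend only on the class of $t$ in this finite group, and Equation \ref{thetanu} defines $\Theta_m(t\Lambda)$. If $\kappa\in\cC$ is the class of an archimedean element of sign $-1$, then $a(\nu,\kappa t\Lambda)=-a(\nu,t\Lambda)$. When $\kappa=1$ all these numbers vanish and our statements are trivial, so we assume that $\kappa\neq1$.

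The map $z\mapsto z/\bar z$ sends $\A_L^\times/L^\times\A_F^\times$ onto $\cC$, and we let $H/L$ be the corresponding class field. It is Galois over $F$, and each element of $\Gal(H/F)$ outside $\cC$ has order two and inverts $\cC$. Complex conjugation at any real place of $L$ is $\kappa$. In particular, $H$ is a CM-field if $L$ is totally real.

Let $v$ be a good prime. Then $v$ is unramified in $L$, and near $v$ the lattice $\Lambda$ is an $\cO_L$-ideal. We fix a generator $x_v\in L_v^\times$ and put $\beta_v=\beta N(x_v)$. The group $\mathcal K$ contains the maximal compact subgroup of $T(F_v)$ whenever $v$ is good or divides $p$. Such primes are therefore unramified in $H$, and those that are inert in $L$ split completely in $H/L$.

\begin{definition}
Let $i\in\{1,2\}$ and let $\fl$ be a good prime that is inert in $L$. The quadratic character of $L/F$ is trivial on $\varpi_{\fp_i}\varpi_\fl$, so there are $\beta^\sharp\in F^+$ and a finite id\`ele $z$ of $L$ with
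\[
\beta^\sharp N(z)=\beta\varpi_{\fp_i}\varpi_\fl .
\]
Any resulting $\Lambda^\sharp=(z\Lambda,\beta^\sharp,\pm1)$ is called an \emph{$(i,\fl)$-neighbour}. We put
\[
I_m(\Lambda^\sharp)=\sum_{\nu\in F^+,\ \Tr\nu=m}\frac{\ord_\fl(\nu/\beta_\fl)+1}{2}\;a(\nu,\Lambda^\sharp).
\]
\end{definition}

The element $\beta^\sharp$ is odd at every prime above $p$, so the sum is finite by Equation \ref{ultra}. It is an integer, because $\ord_\fl(\nu/\beta_\fl)$ is odd in every non-zero term. The form $\Tr(\beta^\sharp N)$ is the norm form of the quaternion algebra mentioned in the introduction.

\subsection{Kirillov functions}\label{kirillov}

We use $\Qb\subset\mathbb C$ as a field of coefficients. Fix a character $\psi\colon\cC\to\Qb^\times$ with $\psi(\kappa)=-1$. It defines a dihedral projective representation of $G_F$. By Tate's theorem \cite[\S6]{Ser} this lifts to a representation with finite image, necessarily of the form
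\[
r=\Ind_L^F\xi,\qquad \xi|_{T(\A_F)}=\psi .
\]
The representation $r$ is irreducible and totally odd. Inertia acts by scalars at the good primes and above $p$. After twisting by a character supplied by the Grunwald--Wang theorem, we may assume that $r$ is unramified above $p$.

Let $\rho_v$ be the Langlands parameter of a generic representation of $\GL_2(F_v)$, in the unitary normalisation. We write $\cW(\rho_v)$ for the space of functions $W$ on $F_v^\times$ such that $|y|^{1/2}W(y)$ lies in its Kirillov model for the standard additive character. We use two facts from \cite[\S\S1--4]{JL}.
\begin{enumerate}[label=(K\arabic*)]
\item Let $E/F_v$ be a quadratic \'etale algebra, $\gamma\in F_v^\times$, and $\eta$ a character of $E^\times$ such that $\Ind\eta$ is generic. For a Schwartz function $\varphi$ on $E$, the function
\[
W(\gamma N(x))=\int_{N(t)=1}\varphi(tx)\eta(tx)\,dt,
\]
extended by zero, lies in $\cW(\Ind\eta)$. The map $\varphi\mapsto W$ is equivariant for the Weil representation of $\SL_2(F_v)$ attached to $(E,\gamma N)$. It is surjective if $E$ is split.
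\item Suppose that $\rho_v$ has no monodromy and that inertia acts by a scalar character $\eta$. Let $g_v$ be an element of the Weil group with image $\varpi_v$. Put
\[
W_v^\circ(\varpi_v^nu;\rho)=\eta(u)\tr\Sym^n\rho(g_v)\qquad(u\in\cO_v^\times),
\]
which is zero for $n<0$. Then $W_v^\circ(y/\gamma;\rho)$ lies in $\cW(\rho_v)$. It is fixed by the matrices in $\SL_2(F_v)$ with $a,d\in\cO_v$, $b\in(\gamma\fD_F)^{-1}$ and $c\in\gamma\fD_F$. If $v\nmid\fD_F$ and $\delta$ is one of the two characters in $\rho_v$, then $\delta\cdot1_{\cO_v}$ lies in $\cW(\rho_v)$ and is fixed by the Iwahori subgroup of $\SL_2(F_v)$.
\end{enumerate}

Apply (K1) at all primes away from $p$ to $(L,\beta N)$, to $\xi$ and to the characteristic function $\varphi$ of the completion of $\Lambda$. We give the stabiliser of $\varphi$ volume one. The result is a function
\[
W^p(y)=W_S(y)\prod_{v\text{ good}}\xi(x_v)W_v^\circ(y/\beta_v;r),\qquad W_S\in\bigotimes_{v\mid S}\cW(r_v).
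\]
For $v\mid p$ the eigenvalues of Frobenius in $r$ are the two square roots of $\xi(\varpi_v)$. A \emph{stabilisation} $\alpha=(\alpha_v)_{v\mid p}$ is a choice of one eigenvalue at each such $v$. We put $\alpha(y)=\prod_{v\mid p}\alpha_v^{v(y)}$ and write $\langle\,\cdot\,\rangle$ for the average over all stabilisations. Define a function on the finite id\`eles of $F$ by
\[
W(y)=W^p(y)\,\langle\alpha(y/\beta)\rangle .
\]

\begin{prop}\label{unfold}
Let $\Lambda^\sharp=(z\Lambda,\beta^\sharp,1)$ for a finite id\`ele $z$ of $L$ and some $\beta^\sharp\in F^+$, and put $y=\beta^\sharp N(z)/\beta$. There is an integer $C>0$, depending only on $\Lambda$, such that for all $\nu\in F^+$,
\[
a_\psi(\nu,\Lambda^\sharp):=\sum_{t\in\cC}\psi(t)^{-1}a(\nu,t\Lambda^\sharp)=C\,\xi(z)\,W(\nu/y).
\]
In particular, $a_\psi(\nu,\Lambda)=C\,W(\nu)$.
\end{prop}
\begin{proof}
Above $p$, the function $\langle\alpha(\,\cdot\,/\beta)\rangle$ takes the value $\xi(x)$ at $\beta N(x)$ and vanishes elsewhere. So $W$ is given by the integral in (K1) over all of $T(\A_{F,f})$, with $\varphi=1$ above $p$. If $\nu/\beta^\sharp$ is not a norm, both sides vanish by Hasse's norm theorem. Otherwise write $\nu=\beta^\sharp N(x)$. Let $U^+$ be the kernel of $\sgn$ on $T(F)\cap\mathcal K$, and put $C=2[U^+:U]$. Unfolding the sum over $U\backslash T(F)$ against the sum over $\cC$ gives
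\[
a_\psi(\nu,\Lambda^\sharp)=C\sgn(x)\int_{T(\A_{F,f})}\varphi(txz^{-1})\psi(t)\,dt .
\]
At each real place of $F$ that splits in $L$, the character $\xi$ is odd at exactly one of the two places above it. Hence the finite part of $\xi$ takes the value $\sgn(x)$ at $x$, and the formula follows.
\end{proof}

\section{A modularity theorem}\label{modularity}

We now fix an embedding $\iota\colon\Qb\to\Qpb$ of the coefficients and omit it from the notation. It is unrelated to $j_1$ and $j_2$, and we will vary it at the end. We work in one of two situations: either $L$ is totally real and $\psi$ is any odd character, or $\psi$ and $M$ are as in Theorem \ref{mixed}.

\subsection{Some Galois cohomology}\label{cocycles}

Let $E$ be a CM-field with complex conjugation $\kappa$. For an ideal $\mathfrak A$ with $\mathfrak A^h=(a)$, put $[\mathfrak A]=(a/\kappa a)^{1/h}\in E^\times\otimes\Q$. This is well defined, because $u/\kappa u$ is a root of unity for every unit $u$. If $j\colon E\to\Qpb$ induces the prime $\mathfrak P$, then
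\[
\lambda_{E,j}(z)=\log j[\operatorname{div}z]-\log j\big((z/\kappa z)_{\mathfrak P}\big)
\]
is a continuous homomorphism on $\A_E^\times/E^\times$. If $L$ is totally real, we define
\[
\lambda_i=\lambda_{H,j_i}+\lambda_{H,j_iw_i},\qquad \ell_i(\mathfrak A)=\log N_i[\mathfrak A].
\]
In the situation of Theorem \ref{mixed}, we define instead
\[
\lambda_i=\tfrac{2}{\#\cC}\,\lambda_{M,j_i}\circ\Nm_{H/M},\qquad \ell_i(\mathfrak A)=\tfrac{2}{\#\cC}\log j_i[\Nm_{H/M}\mathfrak A].
\]
In both cases $\lambda_i$ is a homomorphism $G_H\to\Qpb$ that is invariant under $w_i$ and unramified outside $\fp_i$.

For each prime $v$ of $F$ choose a prime $\fL_v$ of $H$ above it, with $\fL_{\fp_i}$ the prime induced by $j_i$. Choose a corresponding embedding of the local Weil group $\Omega_v$ into the global Weil group. Let $g_v\in\Omega_v$ have image $\varpi_v$, and lift $w_i$ to $g_{\fp_i}$. For $v$ not split in $L$, put
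\[
\cL_{i,v}=\sum_{t\in\cC}\psi(t)\,\ell_i(t^{-1}\fL_v).
\]
For $z\in H_{\fL_v}^\times$ we then have
\begin{equation}\label{lambdasum}
\sum_{t\in\cC}\psi(t)\lambda_i(t^{-1}z)=\ord(z)\,\cL_{i,v}-\begin{cases}2\log j_i(Nz)&\text{if }v=\fp_i,\\0&\text{otherwise,}\end{cases}
\end{equation}
and likewise with $\psi^{-1}$ in place of $\psi$. In the first situation the last term comes from $t=1$ and $t=\kappa$. In the second, $\lambda_i(t^{-1}z)=\psi(t)\lambda_i(z)$, so the sum equals $2\lambda_{M,j_i}(\Nm_{H/M}z)$.

\begin{prop}\label{cocycle}
There is a cocycle $c_i\colon G_F\to\ad^0r$, vanishing on inertia at all good primes, with the following properties. Write $\tr r+\eps t_i$ for the trace of $(1+\eps c_i)r$, where $\eps^2=0$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item The function $t_i$ vanishes on $G_L$. If $g\in\Omega_v$ acts non-trivially on $L$ and has image $y\in F_v^\times$, then
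\[
t_i(g)=\xi(w_i^{-1}g)\cdot\begin{cases}o(g)\cL_{i,v}-4\log j_i(y)&\text{if }v=\fp_i,\\ o(g)\cL_{i,v}&\text{otherwise.}\end{cases}
\]
Here $o(g)$ is the valuation of the image of $g^2$ in $H_{\fL_v}^\times$. It equals $v(y)$ if $v$ is good or divides $p$.
\item For $v\mid p$, the class of $c_i|_{G_{F_v}}$ lies in $\Hom(G_{F_v},\Qpb)\cdot r(g_v)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a basis in which $r(G_L)$ is diagonal. The group $G_F$ acts on the antidiagonal matrices through $\Gal(H/F)$, and $t\in\cC$ multiplies the two entries by $\psi(t)^{\pm1}$. Write $w=w_i$, and for $h\in G_H$ put
\[
c_i(h)=\sum_{t\in\cC}\lambda_i(t^{-1}ht)\,r(tw^{-1}t^{-1}).
\]
This homomorphism is equivariant for $G_L$ by construction, and for $w$ because $\lambda_i$ is invariant under $w$. By inflation-restriction it extends to an antidiagonal cocycle on $G_F$. It vanishes on inertia at the good primes, since $\lambda_i$ does.

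We have $t_i(g)=\tr(c_i(g)r(g))$, which is zero on $G_L$. If $g\notin G_L$, then $g^2\in G_H$, and the cocycle relation gives
\[
2t_i(g)=\tr\big(c_i(g^2)r(g)\big)=\sum_{t\in\cC}\lambda_i(t^{-1}g^2t)\big(\xi(tw^{-1}t^{-1}g)+\xi(gtw^{-1}t^{-1})\big).
\]
The substitution $t\mapsto gtw^{-1}$ turns the first half of this sum into the second. Moreover, $\xi(tw^{-1}t^{-1}g)=\psi(t)\xi(w^{-1}g)$. If $v$ is good or divides $p$, then $H_{\fL_v}=L_v$ and the image of $g^2$ in $L_v^\times$ is $y$. Part (a) now follows from Equation \ref{lambdasum}.

Let $v\mid p$, and view $c_i|_{G_{L_v}}$ as a homomorphism on $L_v^\times$. On the units it is a multiple of $r(g_v)$, by Equation \ref{lambdasum} for $\psi$ and $\psi^{-1}$. Its value at $\varpi_v$ is antidiagonal and commutes with $r(g_v)$, so it is also a multiple of $r(g_v)$. Since restriction to $G_{L_v}$ is injective on $H^1$, this proves (b).
\end{proof}

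Let $c$ be a linear combination of $c_1$ and $c_2$. By (b), the restriction of $(1+\eps c)r$ to each $v\mid p$ is a sum of two characters. So the deformation is nearly ordinary for every stabilisation $\alpha$. Write $\alpha_v^{v(y)}(1+\eps\theta_v(y))$ for the character that lifts $\alpha_v$. If $g\in\Omega_v$ has image $y$ with $v(y)$ odd, its trace is $2\eps\alpha_v^{v(y)}\theta_v(y)$, and $\xi(w_i^{-1}g)=\xi(w_i^{-1}g_v)\alpha_v^{v(y)-1}$. Such $y$ generate $F_v^\times$. For $c=c_i$ we therefore obtain
\begin{equation}\label{localchar}
\theta_v(y)=\frac{\xi(w_i^{-1}g_v)}{2\alpha_v}\,v(y)\,\cL_{i,v}-\begin{cases}2\alpha_v^{-1}\log j_i(y)&\text{if }v=\fp_i,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The deformation ring}

Fix a stabilisation $\alpha$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and let $\bar r$ be the reduction of $r$. Since $\psi(\kappa)=-1$ and $p$ is odd, $\bar r$ is absolutely irreducible and its image has order prime to $p$. It is unramified above $p$, whereas $F(\zeta_p)/F$ is totally ramified there. Hence $\bar r(G_{F(\zeta_p)})=\bar r(G_F)$. At each $v\mid p$ the two characters of $\bar r$ are distinct.

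Let $\cR$ be the universal ring for the deformations $\rho$ of $\bar r$ such that
\begin{itemize}
\item $\det\rho=\det r$, and $\rho=r$ on the inertia group at every good prime;
\item for each $v\mid p$, the restriction $\rho|_{G_{F_v}}$ has a free quotient of rank one whose character $\delta_v$ lifts the reduction of $\alpha_v^{v(\cdot)}$.
\end{itemize}
There is no condition above $S$. Put $d=[F:\Q]$ and $\delta=\prod_{v\mid p}\delta_v$. The character $\delta$ makes $\cR$ an algebra over $\mathcal A=\cO[[1+p\cO_{F,p}]]$, a power series ring in $d$ variables. Let $\mathbf a=(a_\sigma)$ be a tuple of positive multiples of $\#(\cO_F/p)^\times$, indexed by the embeddings $\sigma\colon F\to\Qpb$. Let $P_{\mathbf a}\subset\mathcal A$ be the prime given by $u\mapsto\prod\sigma(u)^{a_\sigma}$. These primes have zero intersection. A $\Qpb$-point of $\cR$ above one of them is called \emph{classical}.

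\begin{lemma}\label{inputs}
The ring $\cR/P_{\mathbf a}$ is finite over $\cO$. Each of its $\Qpb$-points $\rho$ is attached to a cuspidal automorphic representation of $\GL_2(\A_F)$ of weight $(2a_\sigma+1)_\sigma$, and satisfies $H^1_f(F,\ad^0\rho)=0$.
\end{lemma}
\begin{proof}
We use \cite[Theorems 9.1 and 10.2]{Tho}, which say the following. Let $F'$ be a CM-field not containing $\zeta_p$. Consider a polarised residual representation of $G_{F'}$ that has adequate image on $G_{F'(\zeta_p)}$ and comes from an ordinary regular algebraic cuspidal representation. Then its finitely ramified ordinary polarised lifts of regular weight are automorphic. Moreover, the ring of polarised deformations that are semistable ordinary of a given regular weight, and unramified outside a given finite set of split primes, is finite over $\cO$.

Take $F'/F$ quadratic and linearly disjoint from the field cut out by $\bar r$. We require it to be split above $p$, above $S$, and wherever $r$ ramifies. An irreducible group of order prime to $p$ is adequate. The weight one form attached to $r$ lies in an ordinary family \cite[Theorem 3]{Wil}, which gives the residual automorphy.

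For $v\mid p$ the local lifting ring of weight $\mathbf a$ is formally smooth, because the $H^2$ of an unramified mod $p$ character of $G_{F_v}$ vanishes. Its characteristic zero points are extensions of crystalline characters whose Hodge--Tate weights differ by $2a_\sigma\geq2$, so they are crystalline and ordinary. Thorne's ring for $\bar r|_{G_{F'}}$ therefore maps to $\cR/P_{\mathbf a}$, and this map is finite \cite[Lemma 1.2.3]{BLGGT}. This proves finiteness. Automorphy over $F$ follows by quadratic descent.

Finally, Newton and Thorne \cite[\S5]{NT} prove that $H^1_f(F,\ad^0\rho)=0$ for a regular algebraic cuspidal representation of $\GL_2(\A_F)$, unless it has CM by a subfield of $F(\zeta_{p^\infty})$. That case is excluded, because $\bar r$ is irreducible on $G_{F(\zeta_p)}$.
\end{proof}

\begin{prop}\label{dense}
The ring $\cR$ is reduced, and its classical points are Zariski dense.
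\end{prop}
\begin{proof}
The local conditions at the good primes and above $p$ are unobstructed. At a good prime the tangent space consists of the unramified classes. At $v\mid p$ it is the $H^1$ of the upper triangular matrices of trace zero, and has dimension $h^0(F_v,\ad^0\bar r)+2[F_v:\Q_p]$. The Greenberg--Wiles formula thus receives a contribution $2d$ from $p$ and $-d$ from the real places. Above $S$, the excess $h^1-h^0$ equals the dimension $h^2$ of the local obstruction space. Since $H^0(F,\ad^0\bar r)=H^0(F,\ad^0\bar r(1))=0$, the standard presentation \cite{Bo2} takes the form
\[
\cR\cong\cO[[X_1,\dots,X_{n+d}]]/(f_1,\dots,f_n).
\]
By Lemma \ref{inputs} and Nakayama's Lemma, $\cR$ is finite over $\mathcal A$. It is therefore a complete intersection of dimension $d+1$, and hence free over the regular ring $\mathcal A$.

Let $\rho$ be a point of $(\cR/P_{\mathbf a})[1/p]$. A tangent vector at $\rho$ is a class in $H^1(F,\ad^0\rho)$ that is unramified at the good primes. It is crystalline above $p$, again because the weights differ by at least two. Above $S$ the local automorphic representation is generic, so $H^2(F_v,\ad^0\rho)=0$ and every local class is unramified. The tangent vector thus lies in $H^1_f(F,\ad^0\rho)=0$. So $(\cR/P_{\mathbf a})[1/p]$ is a product of fields. As $\cR$ is free over $\mathcal A$, it embeds into the product of these rings over all $\mathbf a$.
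\end{proof}

Let $\cR'$ be the reduced quotient of $\cR$ that corresponds to the irreducible components through the point $(r,\alpha)$. Its classical points are again dense. The two rings have the same localisation at $(r,\alpha)$, so every homomorphism $\cR\to\cO[\eps]$ that lifts this point factors through $\cR'$.

\subsection{Kirillov functions in families}

\begin{prop}\label{family}
There is a function $W_S(y;\rho)$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For each $y$ it is a polynomial in the traces $\tr\rho(g)$, with $g\in\Omega_v$ and $v\mid S$. Its coefficients lie in a fixed number field, have bounded denominators, and are independent of $\iota$ and $\alpha$. It vanishes for $y$ outside a fixed compact subset of $\prod_{v\mid S}F_v$.
\item The function
\[
W^p(y;\rho)=W_S(y;\rho)\prod_{v\text{ good}}\xi(x_v)W_v^\circ(y/\beta_v;\rho)
\]
equals $W^p(y)$ at $\rho=r$. For $\rho$ in a dense set $\mathcal Z$ of classical points of $\cR'$, and also for $\rho=r$, it is a vector of $\bigotimes_{v\nmid p}\cW(\rho_v)$ that is fixed by $\Gamma_0(\fn)_\fq$ for every prime $\fq\nmid p$ of $k$.
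\end{enumerate}
\end{prop}
\begin{proof}
Let $v\mid S$. At the $\Qpb$-points of $\cR'$, the eigenvalues of inertia at $v$ are roots of unity of bounded order. The traces of inertia are thus constant on each irreducible component, so they agree with those of $r$. We construct a smooth $\SL_2(F_v)$-module $\mathcal S_v$ over $\Qb$, independent of $\rho$, with equivariant maps $\mathcal S_v\to\cW(\rho_v)$ that are surjective for $\rho=r$.

Suppose that $r_v$ is irreducible. Only finitely many representations have the same determinant and the same restriction to inertia as $r_v$. Arguing on each component again, we find that $\rho_v\cong r_v$ at every point. We take for $\mathcal S_v$ the $\Qb$-valued functions in $\cW(r_v)$.

Suppose that $r_v$ is reducible. Then at every point the semisimplification of $\rho_v$ is a sum $\chi_1\oplus\chi_2$, and $\tr\rho$ is a function on $F_v^\times$. We omit from $\mathcal Z$ the points at which $\chi_1/\chi_2=|\cdot|^{\pm1}$. They lie in a closed set that does not contain $r$, so $\mathcal Z$ remains dense. Let $\mathcal S_v$ be the direct sum, over $y_0\in F_v^\times$, of copies of the Schwartz space of $F_v^2$. We send a function $\Phi$ in the copy indexed by $y_0$ to
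\[
y\longmapsto\int_{F_v^\times}\Phi(ya,a^{-1})\,\tr\rho(y_0ya^2)\,\det r(a)^{-1}\,d^\times a .
\]
This is $\chi_1(y_0)$ times the map in (K1) for $(\chi_1,\chi_2)$, plus $\chi_2(y_0)$ times the map for $(\chi_2,\chi_1)$. It is therefore equivariant, and varying $y_0$ shows that it is surjective at $r$. The integrand is invariant under a fixed open group of units. So the integral is a finite linear combination of traces, with denominators bounded independently of $y$.

For $\fq\in S$, the Weil representation of $(L,\beta N)$ restricts on $\SL_2(k_\fq)$ to that of $(B,\Nm)$. There the characteristic function of the Eichler order $R_\fq$ is fixed by $\Gamma_0(\fn)_\fq$, and hence so is $W_S$. Lift $W_S$ to $\bigotimes_{v\mid S}\mathcal S_v$ and average the lift over the compact group $\prod_{\fq\in S}\Gamma_0(\fn)_\fq$. We define $W_S(y;\rho)$ to be the image of this invariant lift. It satisfies (a), and it has the required invariance above $S$.

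At a good prime $v$, the dual of $\Lambda$ for the reduced norm form is $(\beta_v\fD_{F/k})^{-1}\Lambda$. It lies between $\Lambda$ and $\fn^{-1}\Lambda$. So $\beta_v\fD_{F/k}$ is integral and divides $\fn$, and the invariance follows from (K2).
\end{proof}

\subsection{The modularity theorem}

Let $\Delta$ denote the diagonal restriction $q^\nu\mapsto q^{\Tr\nu}$. The operator $U_p(\sum a_mq^m)=\sum a_{pm}q^m$ preserves $S_2(\fn)$, since $p\mid\fn$. We use the classicality of ordinary $p$-adic cusp forms of weight two in the following form.

\begin{theorem}[Katz, Hida]\label{hida}
Let $g=\sum_{m\in\cO_k^+}a_mq^m$ have coefficients in $\cO$. Suppose that for every $n$ there are finitely many cusp forms $g_\omega$ on $\Gamma_0(\fn)$ over $\Qpb$, of weights $\omega$, such that
\[
\sum_\omega u^\omega g_\omega\equiv\Nm_{k/\Q}(u)^2g\mod p^n\qquad\text{for all }u\in(\cO_k\otimes\Z_p)^\times .
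\]
Then $e^{\ord}g=\lim U_p^{n!}g$ exists and lies in $S_2(\fn)$.
\end{theorem}

By the $q$-expansion principle \cite[\S1.9]{Katz}, the hypothesis says that $g$ is a $p$-adic cusp form of parallel weight two. The conclusion is then Hida's control theorem \cite[Theorem 2.4]{Hi1}, \cite[Chapter 4]{Hi2}; see also \cite{TX}.

\begin{theorem}\label{modular}
Let $\tilde\rho=(1+\eps c)r$ for a linear combination $c$ of $c_1$ and $c_2$, and let $\tilde\delta$ be the character of $(F\otimes\Q_p)^\times$ in $\tilde\rho$ that lifts $\alpha$. Write
\[
f^{(0)}+\eps f^{(1)}=\sum_{\nu\in F^+,\ \nu\text{ integral at }p}W^p(\nu;\tilde\rho)\,\tilde\delta(\nu)\,q^\nu .
\]
Then $\Delta f^{(0)}\in S_2(\fn)$. If $\tilde\delta$ is trivial on $(\cO_k\otimes\Z_p)^\times$, then $e^{\ord}\Delta f^{(1)}$ exists and lies in $S_2(\fn)$.
\end{theorem}
\begin{proof}
The same formula, applied to the universal deformation, defines a series $\mathbf f$. After multiplying by a power of $p$, we may assume that its coefficients lie in $\cR'$. We extend $\iota$ to an isomorphism $\mathbb C\cong\Qpb$.

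Let $z\in\mathcal Z$ have weight $\mathbf a$, and write $\delta_z(y)=\delta_z^{\rm sm}(y)\prod\sigma(y)^{a_\sigma}$. By local-global compatibility at $p$ \cite{Ski}, the components of $\delta_z^{\rm sm}$ are unramified characters that occur in the local parameters of the automorphic representation at $z$. In that representation, take the vector that has lowest weight at infinity and is given by $W^p(\,\cdot\,;\rho_z)\,\delta_z^{\rm sm}1_{\cO_{F,p}}$ at the finite places. It defines a holomorphic cusp form whose coefficient at a $p$-integral $\nu\in F^+$ is
\[
|\nu|_f^{1/2}\,W^p(\nu;\rho_z)\,\delta_z^{\rm sm}(\nu)\prod_\sigma\sigma(\nu)^{a_\sigma+1/2}=W^p(\nu;\rho_z)\,\delta_z(\nu).
\]
So this form is the specialisation $\mathbf f_z$. By Proposition \ref{family} and (K2), $\Delta\mathbf f_z$ is a cusp form on $\Gamma_0(\fn)$. Its weight $\omega$ satisfies $u^\omega=\Nm_{k/\Q}(u)^2\delta_z(u)^2$. The same argument with $\mathbf a=0$ applies to the cuspidal representation of weight one induced from $\xi$ \cite[\S12]{JL}. It shows that $\Delta f^{(0)}\in S_2(\fn)$.

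After multiplying $c$ by a power of $p$, the pair $(\tilde\rho,\tilde\delta)$ defines a homomorphism $\cR'\to\cO[\eps]$. Let $\phi\colon\cR'\to\cO$ be its $\eps$-coefficient, and fix $n$. The ring $\cR'$ is compact, and the kernels of the points of $\mathcal Z$ have zero intersection. So there is a finite set $\Sigma\subset\mathcal Z$ such that $\phi\bmod p^n$ factors through the image of $\cR'$ in $\prod_{z\in\Sigma}\Qpb$. This image is finite and free over $\cO$, so we can lift $\phi\bmod p^n$ to an $\cO$-linear form on it. After enlarging $\Sigma$ by Galois conjugates, we obtain constants $b_z\in\Qpb$ with $\phi\equiv\sum_{z\in\Sigma}b_zz\bmod p^n$ on $\cR'$. Apply this to the coefficients of $\delta(u)^2\Delta\mathbf f$. Since $\tilde\delta(u)=1$, we find that
\[
\sum_{z\in\Sigma}b_z\,\delta_z(u)^2\,\Delta\mathbf f_z\equiv\Delta f^{(1)}\mod p^n\qquad\text{for all }u\in(\cO_k\otimes\Z_p)^\times.
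\]
Theorem \ref{hida} completes the proof.
\end{proof}

\section{Analytic proof}\label{analytic}

\subsection{Extracting the Fourier coefficients}

To each stabilisation $\alpha$ we attach the cocycle $c_\alpha=\frac12(\alpha_{\fp_2}c_2-\alpha_{\fp_1}c_1)$. By Equation \ref{localchar}, the character lifting $\alpha$ is $\tilde\delta(y)=\alpha(y)(1+\eps\theta_\alpha(y))$, where
\[
\theta_\alpha(y)=\log\frac{j_1(y)}{j_2(y)}+\sum_{i=1}^2\frac{(-1)^i}{4}\sum_{v\mid p}\frac{\alpha_{\fp_i}}{\alpha_v}\,\xi(w_i^{-1}g_v)\,\cL_{i,v}\,v(y).
\]
It is trivial on $(\cO_k\otimes\Z_p)^\times$, so Theorem \ref{modular} applies to the resulting series $f_\alpha^{(0)}+\eps f_\alpha^{(1)}$. We average over the stabilisations and put $h=\langle\alpha(\beta)^{-1}f_\alpha^{(1)}\rangle$. Then
\begin{equation}\label{eord}
e^{\ord}\Delta h\in S_2(\fn).
\end{equation}
Let $\partial_iW^p$ be the $\eps$-coefficient of $W^p(\,\cdot\,;(1+\eps c_i)r)$. The coefficient of $h$ at a $p$-integral $\nu\in F^+$ is
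\begin{equation}\label{hcoeff}
W(\nu)\log\frac{j_1(\nu)}{j_2(\nu)}+\sum_{i=1}^2(-1)^i\Big(A_i(\nu)+\sum_{v\mid p}B_{i,v}(\nu)\,v(\nu)\Big),
\end{equation}
where for all $\nu\in F^+$ we define
\begin{align*}
A_i(\nu)&=\tfrac12\,\partial_iW^p(\nu)\,\langle\alpha_{\fp_i}\,\alpha(\nu/\beta)\rangle,\\
B_{i,v}(\nu)&=\tfrac14\,\xi(w_i^{-1}g_v)\,\cL_{i,v}\,W^p(\nu)\,\langle\alpha_{\fp_i}\alpha_v^{-1}\,\alpha(\nu/\beta)\rangle .
\end{align*}

\begin{lemma}\label{support}
The functions $W$, $A_i$ and $B_{i,v}$ are invariant under $\nu\mapsto p^2\nu$. On the support of each of them, every valuation above $p$ has a fixed parity. If $A_i(\nu)\neq0$, then $\nu$ is odd at every prime above $p$. If $B_{i,v}(\nu)\neq0$, then $\nu$ is odd at every prime above $p$ other than the one below $v$.
\end{lemma}
\begin{proof}
The matrix $\operatorname{diag}(p,p^{-1})$ lies in $\Gamma_0(\fn)_\fq$ for $\fq\nmid p$, and the central character is $\det r$ at every point. The number of $v\mid p$ is even, so the $p$-part of $\det r$ takes the value $\prod(-\alpha_v^2)=\alpha(p^2)$ at $p$. Hence $W^p(p^2y;\rho)=\alpha(p^2)^{-1}W^p(y;\rho)$ on $\mathcal Z$, and by density over $\cR'$. This gives the invariance.

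The average of a monomial in the $\alpha_v$ vanishes unless all its exponents are even. Compared with $\beta$, the parities are thus reversed at $\fp_i$ for $A_i$, and reversed at $\fp_i$ and again at $v$ for $B_{i,v}$. It remains to recall that $\beta$ is even only at $\fp$.
\end{proof}

\subsection{The ordinary projection}

For $n\geq0$ let $E_n(m)$ be the set of $\nu\in F^+$ of trace $m$ such that $p^{2n}\nu$ is integral at $p$. Define the finite sums
\[
X_{i,m}=C\sum_{\nu\in E_0(m)}\Big(A_i(\nu)+\sum_{v\mid p}B_{i,v}(\nu)\,v(\nu)\Big).
\]

\begin{prop}\label{series}
It holds that
\[
\sum_{m\in\cO_k^+}\Big(\sum_{t\in\cC}\psi(t)^{-1}\log\Theta_m(t\Lambda)-X_{1,m}+X_{2,m}\Big)q^m\in S_2(\fn).
\]
\end{prop}
\begin{proof}
The $m$-th coefficient of $U_p^{2n}\Delta h$ is obtained by evaluating Equation \ref{hcoeff} at $p^{2n}\nu$ and summing over $\nu\in E_n(m)$. We treat the three kinds of terms in turn, using Lemma \ref{support}.

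The first term gives $\sum_{\nu\in E_n(m)}W(\nu)\log(j_1(\nu)/j_2(\nu))$. By Proposition \ref{unfold} and Equation \ref{thetanu}, this converges to $C^{-1}\sum_t\psi(t)^{-1}\log\Theta_m(t\Lambda)$ as $n\to\infty$.

By Equation \ref{ultra}, the function $A_i$ vanishes on $E_n(m)\setminus E_0(m)$. So it contributes $\sum_{\nu\in E_0(m)}A_i(\nu)$ for every $n$.

Now fix $i$ and $v$, and let $e\in\{0,1\}$ be the parity of $v(\nu)$ on the support of $B_{i,v}$. Put
\[
G_j=\sum_m\ \sum_{\nu\in E_j(m)}B_{i,v}(\nu)\,q^m=U_p^{2j}G_0 .
\]
The series $G_0$ is a linear combination of the $\Delta f_\alpha^{(0)}$, so all $G_j$ lie in $S_2(\fn)$. Suppose that $\nu\in E_j(m)\setminus E_{j-1}(m)$ lies in the support of $B_{i,v}$. By Equation \ref{ultra}, its denominator above $p$ is concentrated at $v$ and $v'$, and $v(\nu)=v'(\nu)=e-2j$. The total contribution of $B_{i,v}(\nu)(v(\nu)+2n)$ is therefore
\[
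\sum_m\sum_{\nu\in E_0(m)}B_{i,v}(\nu)v(\nu)\,q^m+2nG_n+\sum_{j=1}^n(e-2j)(G_j-G_{j-1}).
\]
Everything after the first sum lies in $S_2(\fn)$.

We now let $2n$ run through the factorials and use Equation \ref{eord}. The space $S_2(\fn)$ is finite-dimensional, hence closed under coefficientwise limits, and the proposition follows.
\end{proof}

\subsection{Identifying the exponents}

By Propositions \ref{cocycle}(a) and \ref{family}(a), expanding $\partial_iW^p$ with the Leibniz rule gives a finite sum
\begin{equation}\label{expand}
X_{i,m}=\sum_{v\text{ not split in }L}u_{i,m,v}(\psi)\,\cL_{i,v}.
\end{equation}
The coefficients $u_{i,m,v}(\psi)$ produced in this way lie in a fixed number field. They depend neither on $\iota$ nor on the branch of the logarithm.

\begin{prop}\label{exponent}
Let $\fl$ be a good prime that is inert in $L$. There is an $(i,\fl)$-neighbour $\Lambda^\sharp$, independent of $\psi$ and $m$, such that
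\[
u_{i,m,\fl}(\psi)=\frac C2\,\xi(w_ig_\fl)\sum_{\nu\in E_0(m)}\frac{\ord_\fl(\nu/\beta_\fl)+1}2\,W\Big(\frac{\nu}{\varpi_{\fp_i}\varpi_\fl}\Big)=\frac12\sum_{t\in\cC}\psi(t)^{-1}I_m(t\Lambda^\sharp).
\]
\end{prop}
\begin{proof}
In the deformation $(1+\eps c_i)r$, the element $g_\fl$ has constant determinant and has trace $\eps\,\xi(w_i^{-1}g_\fl)\cL_{i,\fl}$. The recursion for $\tr\Sym^n$ shows that the $\eps$-coefficient of $W_\fl^\circ(y)$ is
\[
\frac{\ord_\fl(y)+1}{2}\,\xi(w_i^{-1}g_\fl)\,\cL_{i,\fl}\,W_\fl^\circ(y/\varpi_\fl;r).
\]
Since $\alpha_{\fp_i}^2=\xi(w_i^2)$, we also have $\langle\alpha_{\fp_i}\alpha(\nu/\beta)\rangle=\xi(w_i^2)\langle\alpha(\nu/\beta\varpi_{\fp_i})\rangle$. This gives the first equality.

Choose any neighbour $\Lambda_0=(z\Lambda,\beta^\sharp,1)$. By Proposition \ref{unfold}, the middle expression equals
\[
\tfrac12\,\xi(w_ig_\fl)\,\xi(z)^{-1}\sum_{t\in\cC}\psi(t)^{-1}I_m(t\Lambda_0).
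\]
The element $w_ig_\fl$ lies in the Weil group of $L$. Its image $z_0\in\A_L^\times/L^\times$ has as its norm the class of $\varpi_{\fp_i}\varpi_\fl$. The same is true of $z$, if we give it the positive archimedean component $\sqrt{\beta/\beta^\sharp}$. By Hasse's norm theorem, $z_0/z$ is the class of some $t_0\in T(\A_F)$. This element does not depend on $\psi$, and $\xi(w_ig_\fl)\xi(z)^{-1}=\psi(t_0)$. So the second equality holds for $\Lambda^\sharp=t_0\Lambda_0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Define divisors on $H$ with coefficients in $\Qb$ by
\[
D_{i,m}=\frac1{\#\cC}\sum_{\psi\text{ odd}}\ \sum_vu_{i,m,v}(\psi)\sum_{t\in\cC}\psi(t)\,t^{-1}\fL_v .
\]
The group $\cC$ acts on the innermost sum through $\psi$. In particular, $\kappa D_{i,m}=-D_{i,m}$. The function $t\mapsto\log\Theta_m(t\Lambda)$ also changes sign under $\kappa$. Fourier inversion on $\cC$, applied to Proposition \ref{series} and Equation \ref{expand}, therefore gives
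\begin{equation}\label{divisors}
\sum_m\big(\log\Theta_m(t\Lambda)-\ell_1(t\,\iota D_{1,m})+\ell_2(t\,\iota D_{2,m})\big)q^m\in S_2(\fn)\qquad\text{for all }t\in\cC.
\end{equation}
Here $\iota$ acts on the coefficients and $\ell_i$ is extended linearly. No prime above a split prime of $L/F$ occurs in $D_{i,m}$. If $\fl$ is good and inert, Proposition \ref{exponent} shows that the coefficient of $t^{-1}\fL_\fl$ is $\frac12I_m(t\Lambda^\sharp)$.

Equation \ref{divisors} holds for every $\iota$, and $\iota$ enters it only through the coefficients of the $D_{i,m}$. These lie in one number field. Averaging over the embeddings of that field, we may assume that the $D_{i,m}$ have rational coefficients. This does not change the coefficients at the good primes, which were rational already.

Put $x_{i,m}=[D_{i,m}]$. Then $\ell_i(tD_{i,m})=\log N_i(tx_{i,m})$, so Equation \ref{divisors} is part (a). The divisor of $x_{i,m}$ is $D_{i,m}-\kappa D_{i,m}=2D_{i,m}$. This gives (b) for $\fL=\fL_\fl$, and translating $\Lambda^\sharp$ by $\cC$ gives it for the other primes above $\fl$.
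\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Put $D_{i,m}=\sum_vu_{i,m,v}(\psi)\sum_t\psi(t)t^{-1}\fL_v$, so that $X_{i,m}=\ell_i(\iota D_{i,m})$. Averaging Proposition \ref{series} over $\iota$ as before, we may assume that these divisors are rational. We apply the relation $c$ and obtain the stated identity with
\[
y_i=\Big[\tfrac2{\#\cC}\sum_mc_m\Nm_{H/M}D_{i,m}\Big].
\]
Complex conjugation inverts $y_i$, so only primes that split in $M$ can occur in it. Primes that split in $L$ do not occur in $D_{i,m}$. Let $\fl$ be good, inert in $L$ and split in $M$, and let $\mathfrak m$ be the prime of $M$ below $\fL_\fl$. Then $\Nm_{H/M}\fL_\fl=2\mathfrak m$. So the part of $\frac2{\#\cC}\Nm_{H/M}D_{i,m}$ above $\fl$ is $2u_{i,m,\fl}(\psi)(\mathfrak m-\kappa\mathfrak m)$. Hence $\ord_{\mathfrak m}(y_i)=4\sum_mc_mu_{i,m,\fl}(\psi)$, and Proposition \ref{exponent} completes the proof.
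\end{proof}

\begin{proof}[Proof of Corollary \ref{generate}]
We first show that for infinitely many $\fl$ there is an $m$ with $u_{1,m,\fl}(\psi)\neq0$. Under either hypothesis there is a finite id\`ele $y_0$ with $W(y_0)\neq0$. After multiplying by a power of $p^2$, we may take it to be integral at $p$. Let $\mathcal U\subset\widehat\cO_F^\times$ be an open subgroup under which $W$ is invariant. By Chebotarev's Density Theorem, there are infinitely many good primes $\fl\neq\fl'$ such that $y_0\varpi_{\fp_1}\varpi_\fl\,\mathcal U$ contains some $\nu\in F^+$. Since $y_0/\beta$ is a norm, such an $\fl$ is inert in $L$. Multiplying $\nu$ by a totally positive unit in $\mathcal U$, we may assume that the ratios of its real embeddings are bounded independently of $\fl$.

The element $\nu$ is represented by a neighbour and is integral at $p$, so $m=\Tr\nu$ lies in $\cO_k^+$. It contributes a non-zero term to the middle expression in Proposition \ref{exponent}. Suppose that $\gamma\nu$ also contributes, with $\gamma\neq1$. Then $\gamma$ lies in a fixed fractional ideal and is bounded at every real place, so it lies in a finite set independent of $\fl$. The equation $\Tr(\gamma\nu)=\Tr\nu$ gives $\nu/\nu'=-(\gamma'-1)/(\gamma-1)$. This is impossible for large $\fl$, because $\ord_\fl(\nu/\nu')=1$. So $u_{1,m,\fl}(\psi)\neq0$.

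For any fixed $m$, on the other hand, $u_{1,m,\fl}(\psi)=0$ for almost all $\fl$. A cusp form is determined by finitely many of its coefficients. For a large $\fl$ as above, the non-zero series $\sum_mu_{1,m,\fl}(\psi)q^m$ therefore does not lie in $S_2(\fn)$. Hence there is a relation $c$ with $\sum_mc_mu_{1,m,\fl}(\psi)\neq0$.

We write $H^\times\otimes\Qb$ additively and put $Y_i=\sum_t\psi(t)^{-1}tx_{i,c}$. The group $\cC$ acts on $Y_i$ through $\psi$, and $Y_1\neq0$ by Theorem \ref{main}(b). Extend $j_1$ to an algebraic closure of $k$, and write $j_2=j_1\sigma$ with $\sigma\in G_k$ non-trivial on $F$. Equation \ref{reciprocity} gives
\[
\sum_{t\in\cC}\psi(t)^{-1}\Theta_c(t\Lambda)=Y_1+w_1Y_1-\sigma Y_2-\sigma w_2Y_2\quad\text{in }(L^{\rm ab})^\times\otimes\Qb .
\]
The group $G_L$ acts on the four terms through the four conjugates of $\psi$, which are distinct. Replacing $n$ by a multiple, we may assume that $E=L(\Theta_c(t\Lambda)^n:t\in\cC)$ is abelian over $L$. Then $E^\times\otimes\Qb$ is stable under $G_L$, so it contains each of the four terms. It contains $Y_1\neq0$ in particular, and therefore $\psi$ factors through $\Gal(E/L)$.
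\end{proof}

\end{document}
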